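\documentclass[conference]{IEEEtran}

\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\mcl{\mathcal}
\newcommand{\Lmax}[1]{\mcl L_{#1}^{\mathrm{max}}}
\allowdisplaybreaks[2]

\title{A Two-Bit Threshold for Maximal $\alpha$-Leakage and the Direct-Sum Conjecture for Relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The least maximal $\alpha$-leakage with which two data holders can publish an acceptable output is studied. It is shown to have a sharp threshold at two bits, for every $\alpha\in[1,\infty]$. A task on $N$-bit datasets that can be performed with leakage $2-\epsilon$ can be performed deterministically with $O(\log(N/\epsilon))$ bits of communication. In contrast, there is a task, with outputs of polynomial length, that a randomized mechanism performs with leakage $2+\epsilon$ although every deterministic mechanism leaks $N-O(\log(N/\epsilon))$ bits. Maximal leakage per instance is also shown to equal amortized deterministic communication. Together, these results refute the direct-sum conjecture for relations of Feder, Kushilevitz, Naor and Nisan by essentially the largest possible margin: one instance of the task costs $N-O(\log N)$ bits, while polynomially many instances cost little more than two bits each.
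\end{abstract}

\section{Introduction}

A leakage measure tells a designer how much privacy a given level of utility must cost. Liao \textit{et al.} introduced \textit{maximal $\alpha$-leakage} \cite{Liao18}, which runs from mutual information at $\alpha=1$ to the maximal leakage of Issa \textit{et al.} \cite{Issa20} at $\alpha=\infty$, and they asked for its privacy-utility tradeoffs. They later solved the case in which one party holds the dataset and the output must be acceptable with certainty \cite{Liao19}. For all $\alpha>1$, the least leakage is then the logarithm of a fractional covering number. By greedy covering \cite{Lovasz75}, a deterministic mechanism comes within $O(\log N)$ bits of this value on $N$-bit datasets. For one holder, therefore, leakage is essentially the number of bits that must be sent, and noise gains little.

Suppose instead that the dataset is split between two holders, who reach an output by public discussion. Can a randomized discussion that leaks little always be replaced by a short deterministic one? We show that this question is closely tied to the \emph{direct-sum problem} of communication complexity \cite{Yao79}, which asks whether $n$ instances of a task cost $n$ times as much as one. Feder \textit{et al.} found a task in which solving instances together saves $\Theta(\log N)$ bits per instance. The direct-sum conjecture for relations asserts that no task saves more than $O(\log N)$ \cite{FKNN95}. Its best-known motivation is the approach to circuit depth lower bounds in \cite{KRW95}.

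Direct-sum theorems hold for one and two rounds, and for total functions the gap is at most quadratic, up to logarithmic terms \cite{FKNN95,KKN95}. Mackenzie and Saffidine \cite{MS25} found total functions in which a small constant fraction of the cost is saved. We know of no larger published saving for worst-case deterministic communication. Large gaps are known in other models: for average-case zero-error communication under a promise \cite{KMSY14}, and for bounded-error communication, at costs below the logarithm of the input length \cite{GKR16}. The maximal leakage of a protocol was introduced by Prabhakaran and Prabhakaran \cite{PP16} under the name R\'enyi information complexity. They suggested that it might bear on direct-sum questions.

In Section~\ref{sec:mech} we define interactive mechanisms and prove that maximal leakage per instance equals amortized deterministic communication (Theorem~\ref{thm:amort}). In Section~\ref{sec:thr} we prove that noise can be removed at logarithmic cost below two bits of leakage (Theorem~\ref{thm:below}). Our main result is that just above two bits, removing the noise can leak almost as much as publishing one holder's entire dataset (Theorem~\ref{thm:above}). The failure of the direct-sum conjecture follows (Theorem~\ref{thm:ds}).

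\section{Preliminaries}

All alphabets are finite, logarithms are in base $2$, and $N$ is a positive integer.

\begin{definition}[\cite{Liao18}]
For a channel $P_{T|X}$ and $\alpha\in(1,\infty)$, the maximal $\alpha$-leakage $\Lmax{\alpha}(X\to T)$ is
\begin{equation}
\max_{P_X}\frac{\alpha}{\alpha-1}\log\sum_t\Big(\sum_xP_X(x)P_{T|X}(t|x)^\alpha\Big)^{1/\alpha}.
\end{equation}
At the endpoints,
\begin{align}
\Lmax{1}(X\to T)&=\max_{P_X}I(X;T),\\
\Lmax{\infty}(X\to T)&=\log\sum_t\max_xP_{T|X}(t|x).\label{eq:maxl}
\end{align}
\end{definition}

In \cite{Liao18} the measure is defined through an adversary who estimates a randomized function of $X$. The expressions for $\alpha>1$ are \cite[Thm.~2]{Liao18} for a prior of full support. At $\alpha=1$ that theorem gives $I(X;T)$, and we take the worst prior.

The measure is non-decreasing in $\alpha$ and is at most $\log|\mcl X|$ \cite[Thm.~3]{Liao18}. If $T$ is a function of $X$ that takes $s$ values, both endpoints equal $\log s$, so the leakage is $\log s$ for every $\alpha$.

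A \emph{monotone formula} is a binary tree of AND and OR gates with variables at its leaves. We use one fact about them \cite{AKS83,Valiant84}: for $1\le k\le m$, the function that tests whether at least $k$ of $m$ bits equal $1$ has a monotone formula of depth $O(\log m)$.

\section{Interactive Mechanisms}\label{sec:mech}

Alice holds $x\in\mcl X$ and Bob holds $y\in\mcl Y$. Utility is a hard constraint on the output that they publish.

\begin{definition}[Task]
An \emph{$N$-bit task} is a relation $f\subseteq\mcl X\times\mcl Y\times\mcl Z$ with $|\mcl X|,|\mcl Y|\le2^N$. An output $z$ is \emph{valid} for $(x,y)$ if $(x,y,z)\in f$, and every pair must have a valid output. In the task $f^n$, the holders have $(x_1,\dots,x_n)$ and $(y_1,\dots,y_n)$, and they must produce a valid output for each pair $(x_i,y_i)$.
\end{definition}

\begin{definition}[Mechanism]
A \emph{mechanism} is a finite rooted tree. Each internal node is owned by one holder, who announces a child drawn from a distribution that depends only on the node and on that holder's data. The leaf $T$ that is reached is the \emph{transcript}, and each leaf carries an output. The mechanism \emph{performs} $f$ if, for every $(x,y)$, the output is valid with probability one. Its leakage of order $\alpha$ is $\Lmax{\alpha}((X,Y)\to T)$. It has \emph{$r$ rounds} if all leaves have depth $r$ and the owner of a node depends only on its depth.
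\end{definition}

Every mechanism has $r$ rounds for some $r$ once nodes with a single child are inserted, and this does not change its leakage.

\begin{definition}[Leakage and Communication]
$\mcl L_\alpha(f)$ is the infimum of the leakage of order $\alpha$ over mechanisms that perform $f$. The communication complexity $D(f)$ is the least depth of a deterministic binary mechanism that performs $f$. The amortized complexity is
\begin{equation}
\bar D(f)=\lim_{n\to\infty}\frac{D(f^n)}{n}.
\end{equation}
\end{definition}

\begin{remark}\label{rem:det}
The limit exists by subadditivity. A deterministic mechanism with $s$ reachable leaves has leakage $\log s$ at every order, so $\mcl L_\alpha(f)\le D(f)$. The direct-sum conjecture states that $\bar D(f)\ge D(f)-O(\log N)$ for all $N$-bit tasks.
\end{remark}

Our first theorem removes the noise from a mechanism at a logarithmic price per round. When many instances are run in parallel, they share this price.

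\begin{theorem}\label{thm:amort}
Suppose that an $r$-round mechanism performs an $N$-bit task $f$ with leakage $\lambda$ of order $\infty$. Then, for every $n\ge1$,
\begin{equation}\label{eq:amort}
D(f^n)\le n\lambda+r\big(3\log(nN+2)+5\big).
\end{equation}
Consequently, every task satisfies
\begin{equation}\label{eq:oper}
\bar D(f)=\lim_{n\to\infty}\frac{\mcl L_\infty(f^n)}{n}\le\mcl L_\infty(f).
\end{equation}
\end{theorem}

The proof attaches a fixed list of children to each node. The speaker names an entry whose position is not much larger than its likelihood ratio, in the spirit of rejection sampling \cite{HJMR10}. The ratios multiply along the path, and maximal leakage bounds their product. The details are in Appendix~\ref{app:amort}.

For one round, \eqref{eq:amort} is essentially the covering bound of \cite{Lovasz75,FKNN95}. Identity \eqref{eq:oper} is a worst-case, zero-error analog of the theorem of Braverman and Rao \cite{BR14}. Unlike theirs, it contains a limit on both sides.

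\section{The Two-Bit Threshold}\label{sec:thr}

For a single instance, Theorem~\ref{thm:amort} is useful only if there are few rounds. Below two bits, the number of rounds does not matter.

\begin{theorem}[Below Two Bits]\label{thm:below}
Let $f$ be an $N$-bit task and $\epsilon\in(0,1]$. If $\mcl L_\alpha(f)\le2-\epsilon$ for some $\alpha\in[1,\infty]$, or if $\bar D(f)\le2-\epsilon$, then
\begin{equation}
D(f)=O\big(\log((N+2)/\epsilon)\big).
\end{equation}
\end{theorem}

Either hypothesis gives a list of outputs of which Alice can always accept a fraction $p$ and Bob a fraction $q$, with $p+q>1$. A formula for a threshold function then locates an entry that both accept. See Appendix~\ref{app:below}.

We now build a task in which each holder accepts slightly fewer than half of the outputs. For a string
\[
z=(a_1,b_1,\dots,a_L,b_L)\in\{\pm1\}^{2L},
\]
let $w_t=(a_1,b_1,\dots,a_{t-1},b_{t-1})$ be its prefix before step $t$. A \emph{table} assigns a sign to every possible prefix, for $1\le t\le L$. For tables $\phi$ and $\psi$, define the scores
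\begin{equation}
A_\phi(z)=\sum_{t=1}^La_t\,\phi(w_t),\qquad B_\psi(z)=\sum_{t=1}^Lb_t\,\psi(w_t).
\end{equation}

\begin{definition}[Majority Task]
Fix public tables $\phi_x$ and $\psi_y$ for $x,y\in\{0,1\}^N$. In the associated \emph{majority task of length $L$}, the string $z$ is valid for $(x,y)$ if
\begin{equation}
A_{\phi_x}(z)>N\quad\text{and}\quad B_{\psi_y}(z)>N.
\end{equation}
\end{definition}

\begin{theorem}[Above Two Bits]\label{thm:above}
Let $\epsilon\in(0,1]$ and $L=\lceil16(N+1)^2/\epsilon^2\rceil$. There is a majority task $f$ of length $L$ such that, for every $\alpha\in[1,\infty]$,
\begin{itemize}
\item[1.] a $2L$-round randomized mechanism performs $f$ with leakage at most $2+\epsilon$;
\item[2.] every deterministic mechanism that performs $f$ has leakage at least
\begin{equation}\label{eq:lower}
N-2\log\frac{N+1}{\epsilon}-5.
\end{equation}
\end{itemize}
\end{theorem}

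For Part 1, the holders write $z$ one sign at a time. Each controls his or her own score whatever the other does, and each makes it behave as a random walk conditioned to end above $N$. That event has probability close to $1/2$, so it costs about one bit per holder.

For Part 2, consider any set of at most $2^N$ outputs. We couple two uniformly random tables so that their scores nearly cancel on all of these outputs at once. No output in the set is then valid. Comparing this coupling with the number of small mechanisms shows that randomly chosen tables defeat all of them. Appendix~\ref{app:above} has the proof.

\begin{remark}
Constraints that depend on the whole prefix come from Braverman's task \cite{Braverman13}, analyzed in \cite{GKR16}, in which each party constrains one hidden step. Spreading an outcome over many steps by a majority vote is a standard device in coin tossing \cite{Cleve86}. The lower bound uses the translation of protocols into formulas of Karchmer and Wigderson \cite{KW90}, heavy and light edges as in \cite{ST83}, and a count of formulas as in \cite{RS42}.
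\end{remark}

\begin{remark}
The bound \eqref{eq:lower} is optimal up to its logarithmic term. If Alice publishes $x$, Bob can run any mechanism alone in one round. Theorem~\ref{thm:amort} then gives
\[
D(f)\le N+\mcl L_\infty(f)+3\log(N+2)+5
\]
for every $N$-bit task.
\end{remark}

We turn to many instances of the majority task.

\begin{theorem}[Failure of Direct Sum]\label{thm:ds}
The task $f$ of Theorem~\ref{thm:above} has $N$-bit inputs and $O(N^2/\epsilon^2)$-bit outputs, and it satisfies
\begin{itemize}
\item[1.] $D(f)\ge N-2\log((N+1)/\epsilon)-5$;
\item[2.] $D(f^n)\le(2+\epsilon)n+2L(3\log(nN+2)+5)$ for all $n$, and hence $\bar D(f)\le2+\epsilon$;
\item[3.] for $\epsilon=1$ and all $n$,
\begin{equation}
D(f^n)=O\big(n+N\sqrt n\,\log(nN+2)\big).
\end{equation}
\end{itemize}
\end{theorem}

Parts 1 and 2 rule out every bound of the form $D(f)\le\mathrm{poly}(\bar D(f),\log N)$ for relations, even those with outputs of polynomial length. By Theorem~\ref{thm:below}, the constant $2$ in Part 2 cannot be lowered. Part 3 shows that the saving is an unbounded factor as soon as $n$ grows faster than $\log^2N$. The proof is in Appendix~\ref{app:ds}.

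\section{Concluding Remarks}

With one data holder and a hard utility constraint, maximal $\alpha$-leakage is communication up to a logarithmic term. With two holders this remains true below two bits, and it fails completely above two bits. The link returns for many instances, where maximal leakage gives the communication cost per instance.

Our counterexample is a relation, and its tables are obtained by the probabilistic method. It does not address Boolean functions, nor the Karchmer--Wigderson games with $O(\log N)$-bit outputs that are needed in \cite{KRW95}. It does show that a direct-sum theorem for those games must use their special form. It would be of interest to find an explicit example, and one whose outputs are shorter than its communication cost.

\appendices

\section{Proof of Theorem~\ref{thm:amort}}\label{app:amort}

\begin{proof}
\textbf{One instance}: Let $P(\tau|x,y)$ be the probability of the leaf $\tau$. Delete the nodes that no pair reaches with positive probability. By \eqref{eq:maxl},
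\[
Q(\tau)=2^{-\lambda}\max_{x,y}P(\tau|x,y)
\]
is a strictly positive distribution on the leaves. Write $Q(u|v)$ for the probability that it assigns to moving from a node $v$ to its child $u$.

Let Alice own $v$; the other case is symmetric. Let $x$ be an input that reaches $v$ with positive probability for some $y$, and let $P(u|v,x)$ be her transition probability. The ratio
\[
R_x(u)=\frac{P(u|v,x)}{Q(u|v)}
\]
has mean $1$ under $Q(\cdot|v)$. Put $\kappa=N+2$, and draw $u_1,\dots,u_J$ independently from $Q(\cdot|v)$, where $J\ge\kappa\max_{x,u}R_x(u)$. The probability that $\kappa R_x(u_j)<j$ for all $j$ is
\begin{align}
\prod_{j=1}^J\big(1-\mathbb P(\kappa R_x\ge j)\big)
&\le e^{-\mathbb E\lfloor\kappa R_x\rfloor}\nonumber\\
&\le e^{-(\kappa-1)}<2^{-N}.
\end{align}
Hence there is one list in which every such $x$ has an index $j\le\kappa R_x(u_j)$. Fix such a list at each node.

In the deterministic mechanism, the owner of the current node sends the least such index $j$, and both holders move to $u_j$. Every ratio used is positive. The final leaf $\tau$ therefore has $P(\tau|x,y)>0$, and its output is valid. The indices $j_1,\dots,j_r$ satisfy
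\begin{equation}
\prod_{i=1}^rj_i\le\kappa^r\,\frac{P(\tau|x,y)}{Q(\tau)}\le\kappa^r2^\lambda.
\end{equation}

Send each index $j$ with the Elias delta code, which is prefix-free and uses at most $\log j+2\log(1+\log j)+1$ bits. By concavity, the total length is at most
\[
\lambda+r\big(\log\kappa+2\log(1+\lambda/r+\log\kappa)+1\big).
\]
Since $\lambda\le2N$, we have $1+\lambda/r+\log\kappa\le3\kappa$. The length is thus at most $\lambda+r(3\log\kappa+5)$, which is \eqref{eq:amort} for $n=1$.

\textbf{Many instances}: Run $n$ independent copies of the mechanism in parallel. This is an $r$-round mechanism for the $nN$-bit task $f^n$. The sum in \eqref{eq:maxl} factorizes, so its leakage of order $\infty$ is $n\lambda$. The one-instance bound gives \eqref{eq:amort}.

Letting $n\to\infty$ and taking the infimum over mechanisms gives $\bar D(f)\le\mcl L_\infty(f)$. Applying this to $f^m$ and using Remark~\ref{rem:det}, we get
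\[
m\bar D(f)=\bar D(f^m)\le\mcl L_\infty(f^m)\le D(f^m).
\]
Dividing by $m$ and letting $m\to\infty$ proves \eqref{eq:oper}.
\end{proof}

\section{Proof of Theorem~\ref{thm:below}}\label{app:below}

The following lemma combines Newman's sampling argument \cite{Newman91} with the protocol of \cite{KW90}.

\begin{lemma}\label{lem:common}
Let $Q$ be a distribution on a finite set $\Omega$, and let $\delta\in(0,1]$. Let $I_x,J_y\subseteq\Omega$ be given for $x\in\mcl X$ and $y\in\mcl Y$, where $|\mcl X|,|\mcl Y|\le2^N$. Suppose that
\[
Q(I_x)+Q(J_y)\ge1+\delta\quad\text{for all }x,y.
\]
Then a deterministic mechanism outputs an element of $I_x\cap J_y$ using $O(\log((N+2)/\delta))$ bits.
\end{lemma}

\begin{proof}
Draw $m=\lceil8(N+2)/\delta^2\rceil$ independent samples from $Q$. By Hoeffding's inequality, the fraction of samples in a given set falls more than $\delta/4$ below its mean with probability at most $e^{-(N+2)}$. There are at most $2^{N+1}$ sets, so we can fix samples for which this happens to none of them.

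Let $I'_x$ and $J'_y$ be the sets of indices of the samples in $I_x$ and $J_y$. Then $|I'_x|+|J'_y|>m$ for all $x,y$. Put $k=\min_x|I'_x|$, and take a monotone formula of depth $O(\log m)$ that tests whether a subset of $\{1,\dots,m\}$ has at least $k$ elements. It accepts $I'_x$ and rejects the complement of $J'_y$.

The holders walk down the formula and preserve this property. At an OR gate, Alice names a child that accepts $I'_x$. At an AND gate, Bob names a child that rejects the complement of $J'_y$. The leaf that they reach is an index in $I'_x\cap J'_y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:below}]
Call a nonempty rectangle $\mcl A\times\mcl B\subseteq\mcl X\times\mcl Y$ \emph{valid} if one output is valid for all of its pairs. Fix distributions $\mu$ on $\mcl X$ and $\nu$ on $\mcl Y$, and let $\beta$ be the largest value of $\mu(\mcl A)\nu(\mcl B)$ over valid rectangles. We claim that $\beta\ge2^{\epsilon-2}$.

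In any mechanism, $P(\tau|x,y)$ is a function of $x$ times a function of $y$. If the mechanism performs $f$, the pairs that can reach $\tau$ therefore form a valid rectangle. Under the prior $\mu\times\nu$, each posterior is supported on a set of prior probability at most $\beta$, so $I(X,Y;T)\ge\log(1/\beta)$. Monotonicity in $\alpha$ gives $\mcl L_\alpha(f)\ge\log(1/\beta)$.

Similarly, the inputs that reach a leaf of a deterministic mechanism for $f^n$ form a rectangle, and its $n$ projections are valid rectangles for $f$. The leaf has probability at most $\beta^n$ under $(\mu\times\nu)^n$. There are thus at least $\beta^{-n}$ leaves, and $\bar D(f)\ge\log(1/\beta)$. The claim follows under either hypothesis.

Now consider the zero-sum game in which the maximizer picks a valid rectangle, the minimizer picks $(x,y)$, and the payoff is $\mathbf 1\{x\in\mcl A\}+\mathbf 1\{y\in\mcl B\}$. Against a mixed strategy with marginals $\mu$ and $\nu$, some valid rectangle earns
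\[
\mu(\mcl A)+\nu(\mcl B)\ge2\sqrt\beta\ge2^{\epsilon/2}\ge1+\epsilon/3.
\]
By the minimax theorem, one distribution $Q$ on valid rectangles earns at least $1+\epsilon/3$ against every pair. Apply Lemma~\ref{lem:common}, where $I_x$ consists of the rectangles with $x\in\mcl A$ and $J_y$ of those with $y\in\mcl B$. The holders find a valid rectangle containing $(x,y)$ and output its value.
\end{proof}

\section{Proof of Theorem~\ref{thm:above}}\label{app:above}

We first give the coupling on which the lower bound rests.

\begin{lemma}\label{lem:couple}
Let $\mcl S\subseteq\{\pm1\}^{2L}$ have at most $2^N$ elements. There is a bijection $\phi\mapsto\phi^*$ of the set of tables such that, for every $\phi$ and every $z\in\mcl S$,
\begin{equation}\label{eq:cancel}
A_\phi(z)+B_{\phi^*}(z)\le2N.
\end{equation}
\end{lemma}

\begin{proof}
For each prefix $w$, let $(a(w),b(w))$ be a most frequent next pair among the strings of $\mcl S$ that begin with $w$. Break ties arbitrarily, and choose any pair if there is no such string. Define
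\[
\phi^*(w)=-a(w)\,b(w)\,\phi(w).
\]
This multiplies each entry by a fixed sign, so it is a bijection.

Fix $z\in\mcl S$. Call step $t$ \emph{heavy} if $(a_t,b_t)=(a(w_t),b(w_t))$, and \emph{light} otherwise. A light step at least halves the number of strings of $\mcl S$ that agree with $z$ so far. This number starts at $|\mcl S|\le2^N$, never increases, and ends at $1$. Hence $z$ has at most $N$ light steps.

At a heavy step,
\[
a_t\phi(w_t)+b_t\phi^*(w_t)=a_t\phi(w_t)-a_tb_t^2\phi(w_t)=0.
\]
At a light step the same sum is at most $2$. Adding over $t$ gives \eqref{eq:cancel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:above}]
\textbf{Part 1}: This part holds for every choice of tables. Let $G$ be the set of sequences in $\{\pm1\}^L$ whose sum exceeds $N$. A sum of $L$ independent uniform signs takes at most $N+1$ values in $[-N,N]$, each with probability at most $1/\sqrt L$. By symmetry,
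\begin{equation}\label{eq:G}
\frac{|G|}{2^L}\ge\frac12\Big(1-\frac{N+1}{\sqrt L}\Big)\ge\frac12\Big(1-\frac\epsilon4\Big).
\end{equation}

Alice privately draws $\xi$ uniformly from $G$, and Bob independently draws $\eta$ uniformly from $G$. For $t=1,\dots,L$, they announce in turn
\begin{equation}\label{eq:mech}
a_t=\xi_t\,\phi_x(w_t),\qquad b_t=\eta_t\,\psi_y(w_t).
\end{equation}
A holder's earlier private signs are determined by the transcript and that holder's data. Drawing the signs one at a time from their conditional distributions therefore gives a $2L$-round mechanism. Its output is its transcript $z$. The scores are $\sum_t\xi_t>N$ and $\sum_t\eta_t>N$, so $z$ is always valid. In particular, every pair has a valid output.

For fixed $(x,y)$, the string $z$ determines $\xi$ and $\eta$ through \eqref{eq:mech}. Thus $P(z|x,y)\le|G|^{-2}$. By \eqref{eq:maxl} and \eqref{eq:G}, the leakage of order $\infty$ is at most
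\[
\log\frac{4^L}{|G|^2}\le2-2\log\Big(1-\frac\epsilon4\Big)\le2+\epsilon,
\]
where we used $-\log(1-u)\le2u$ for $0\le u\le1/2$. Monotonicity in $\alpha$ covers the other orders.

\textbf{Part 2}: Put $M=2^N$ and $S=\lfloor M/(L+2)\rfloor$. Choose the $2M$ tables $\phi_x,\psi_y$ independently and uniformly. We show that, with positive probability, no deterministic mechanism with at most $S$ reachable leaves performs the task. We may assume that $S\ge1$.

\emph{Step 1: From mechanisms to formulas.} Consider monotone formulas $F$ whose leaves are labeled by strings in $\{\pm1\}^{2L}$. For a set $V$ of strings, let $F(V)$ be the value of $F$ when exactly the leaves with labels in $V$ are true. Define
\[
V_\phi=\{z:A_\phi(z)>N\},\qquad W_\psi=\{z:B_\psi(z)\le N\}.
\]
Say that $F$ \emph{separates} the tables if
\begin{equation}\label{eq:sep}
F(V_{\phi_x})=1\ \text{ and }\ F(W_{\psi_y})=0\quad\text{for all }x,y.
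\end{equation}

Suppose that a deterministic mechanism with $s$ reachable leaves performs the task. Delete its unreachable nodes. Replace Alice's nodes by OR gates and Bob's by AND gates, and label each leaf by its output. Let $\mcl X_v\times\mcl Y_v$ be the nonempty rectangle of pairs that reach a node $v$.

By induction from the leaves, the formula below $v$ satisfies \eqref{eq:sep} for $x\in\mcl X_v$ and $y\in\mcl Y_v$. At a leaf, this says that its output is valid on its rectangle. At a node of Alice, the children partition $\mcl X_v$ and all retain $\mcl Y_v$, so their OR has the property. A node of Bob is symmetric.

After contracting gates with one child and splitting larger gates into binary ones, we obtain a separating formula with $s$ leaves.

\emph{Step 2: A fixed formula rarely separates.} Fix $F$ with at most $S$ leaves. For uniformly random tables $\phi$ and $\psi$, put
\[
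p=\mathbb P\big(F(V_\phi)=1\big),\qquad q=\mathbb P\big(F(W_\psi)=0\big).
\]
Apply Lemma~\ref{lem:couple} to the set $\mcl S$ of labels of $F$, which has at most $S\le2^N$ elements. By \eqref{eq:cancel}, every label in $V_\phi$ lies in $W_{\phi^*}$. Since $F$ is monotone,
\[
F(V_\phi)\le F(W_{\phi^*})\quad\text{for every }\phi.
\]
The table $\phi^*$ is uniform when $\phi$ is, so $p\le1-q$. The $2M$ tables of the task are independent. Hence $F$ separates them with probability
\begin{equation}\label{eq:fixedF}
(pq)^M\le4^{-M}.
\end{equation}

\emph{Step 3: Counting formulas.} A formula with $s$ leaves has at most $4^{s-1}$ possible shapes, $2^{s-1}$ choices of gates, and $4^{Ls}$ choices of labels. The number of formulas with at most $S$ leaves is therefore at most
\[
\frac18\sum_{s=1}^S2^{(2L+3)s}\le\frac14\,2^{(2L+3)S}\le\frac14\,4^M.
\]
By \eqref{eq:fixedF}, with probability at least $3/4$ none of them separates the tables.

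Fix such tables. By Step 1, every deterministic mechanism for the task has more than $M/(L+2)$ reachable leaves. Its leakage of any order exceeds $N-\log(L+2)$. Since $L+2\le17(N+1)^2/\epsilon^2$, this gives \eqref{eq:lower}.
\end{proof}

\section{Proof of Theorem~\ref{thm:ds}}\label{app:ds}

\begin{proof}
\textbf{Parts 1 and 2}: A binary tree of depth $d$ has at most $2^d$ leaves, so Part 1 follows from \eqref{eq:lower}. Part 2 is Theorem~\ref{thm:amort} applied to the mechanism \eqref{eq:mech}.

\textbf{Part 3}: Here $L=16(N+1)^2$. Put $s=\lceil3\sqrt{nL}\rceil$, so that $s=O(N\sqrt n)$. If $s\ge L$, the bound follows from Part 2. Assume that $s<L$. Then $9nL\le s^2<sL$, so $n<s$. We fix the first $L-s$ steps of all $n$ outputs at once, and use the last $s$ steps to correct the scores.

A \emph{start} is an $n$-tuple of prefixes of $L-s$ steps each. Given Alice's data, let $U_i$ be her score on the $i$-th prefix. Call the start \emph{good} for her if $\sum_iU_i^2\le4nL$. For a uniformly random start, each $U_i$ is a sum of $L-s$ independent uniform signs. By Markov's inequality, the start is good for her with probability at least $3/4$. The same holds for Bob. By Lemma~\ref{lem:common} with $\delta=1/2$, they can agree on a start that is good for both, using $O(\log(nN+2))$ bits.

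Fix this start, and restrict both holders to the data for which it is good. Let $k_i$ be the least integer greater than $N+|U_i|$ that has the parity of $s$. Since $N+2\le\sqrt L$,
\[
k_i\le\sqrt L+|U_i|\le s,\qquad\sum_{i=1}^nk_i^2\le10nL\le2s^2.
\]
Let $G_i$ be the set of sequences in $\{\pm1\}^s$ with sum $k_i$. The binary entropy function $h$ satisfies $h(u)\ge4u(1-u)$ and $\binom sj\ge2^{sh(j/s)}/(s+1)$. These give $|G_i|\ge2^{s-k_i^2/s}/(s+1)$, and hence
\begin{equation}\label{eq:prodG}
\prod_{i=1}^n|G_i|\ge2^{ns-2s}(s+1)^{-n}.
\end{equation}

For each $i$, Alice independently draws her remaining private signs uniformly from $G_i$. Bob does the same with his own scores. They complete the $n$ outputs in parallel by \eqref{eq:mech}, in $2s$ rounds. Alice's final scores are $U_i+k_i>N$, and Bob's also exceed $N$.

This stage has $4^{ns}$ transcripts. Given the data, each transcript determines the private signs. By \eqref{eq:maxl}, \eqref{eq:prodG} and the corresponding bound for Bob, its leakage of order $\infty$ is at most
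\[
4s+2n\log(s+1)=O\big(s\log(N+2)\big),
\]
where we used $n<s<L$. Apply Theorem~\ref{thm:amort} to this stage, viewed as one instance of an $nN$-bit task. The stage can be carried out deterministically with $O(s\log(nN+2))$ bits. Adding the cost of choosing the start proves Part 3.
\end{proof}

\end{document}
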